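\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\C}{\mathbb{C}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Sharp Degree Bounds for Higher Syzygies of Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a group of order $d$ acting linearly on a polynomial ring in characteristic $0$. Derksen bounded the degrees of the relations of the invariant ring by $2d$ and conjectured the bound $(i+1)d$ for the $i$-th syzygies. Chardin and Symonds disproved this and obtained $(i+1)d+i-1$. We prove the bound $di+(d-1)(d!\,i)^{1/d}+C_d$. For cyclic groups it is optimal up to the additive constant. We also prove the bound $\beta i+C_G\,i^{1/\beta}$, where $\beta$ is the largest degree of a minimal generator of the invariant ring.
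\end{abstract}

\section{Introduction}
Let $G$ be a finite group acting nontrivially on an $n$-dimensional vector space $V$ over a field $K$. Except in Example~\ref{ex3}, $K$ has characteristic $0$. We write $T=K[V]=K[x_1,\dots,x_n]$ and $R=T^G$. Choose minimal homogeneous generators $f_1,\dots,f_r$ of $R$, and let $S$ be the graded polynomial ring in $r$ variables that maps onto $R$. We use the notation of \cite{Derksen}. The number $\beta_G(V)$ is the largest degree of an $f_a$, and
$$
\beta^i_G(V)=\deg\Tor_i^S(R,K),
$$
where $\deg$ denotes the top degree of a graded vector space. If $I\subseteq T$ is the ideal generated by $f_1,\dots,f_r$, then $\tau_G(V)$ is the least $e$ with $T_e\subseteq I$. It is known that
$$
2\leq\beta_G(V)\leq\tau_G(V)\leq |G|
$$
(see \cite{Fogarty} and \cite[Section 2]{CS}).

Derksen proved that $\beta^1_G(V)\leq 2\tau_G(V)$, and he conjectured that $\beta^i_G(V)\leq(i+1)\tau_G(V)$ for all $i$ (see \cite{Derksen}). Snowden obtained the bound $i|G|^3$ in \cite{Snowden}. Chardin and Symonds showed in \cite{CS} that Veronese rings violate the conjecture, and they proved
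\begin{equation}\label{eqCS}
\beta_G^i(V)\leq(i+1)\tau_G(V)+i-1.
\end{equation}
To our knowledge this is the best general bound independent of $n$. It holds whenever $|G|$ is invertible in $K$. Closely related linear bounds are due to Bruns, Conca and R\"omer for Koszul homology \cite{BCR}, and to Athanasiadis for hypergraph matching complexes \cite{Ath}.

In this paper we determine the correct form of Derksen's conjecture in characteristic $0$, up to an additive constant. The slope $\tau_G(V)$ that he predicted is valid, and the term $i$ in (\ref{eqCS}) can be replaced by a multiple of $i^{1/\tau_G(V)}$.

\begin{theorem}\label{theo1}
For every $d\geq2$ there is a constant $C_d$ with the following property. If $\tau_G(V)\leq d$, for instance if $d=|G|$, then for all $i\geq1$
$$
\beta^i_G(V)\leq di+(d-1)(d!\,i)^{1/d}+C_d.
$$
If $G$ is cyclic of order $d$ and $K$ contains a primitive $d$-th root of unity, then for every $i\geq 1$ there is a representation $V$ with
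$$
\beta^i_G(V)\geq di+(d-1)(d!\,i)^{1/d}-C_d.
$$
\end{theorem}

The second assertion comes from a construction of Ein, Erman and Lazarsfeld \cite{EEL}. The new part is the upper bound. The number $\beta_G(V)$ can be much smaller than $\tau_G(V)$, and if we let the constant depend on the group, then it can serve as the slope.

\begin{theorem}\label{theo2}
There is a constant $C_G$, depending only on $G$, such that for all $V$ and all $i\geq 1$
$$
\beta^i_G(V)\leq\beta i+C_G\,i^{1/\beta},\qquad\text{where }\beta=\beta_G(V).
$$
\end{theorem}

We deduce in Example~\ref{ex2} that $\frac1i\sup_V\beta_G^i(V)$ converges to the Noether number $\beta(G)=\max_V\beta_G(V)$, for every nontrivial finite group. We do not compute the constants $C_d$ and $C_G$. The next bound is weaker for large $i$, but it is explicit.

\begin{theorem}\label{theo3}
Put $\tau=\tau_G(V)$. For all $i\geq1$ we have
$$
\beta^i_G(V)\leq\tau i+\tfrac12+\sqrt{\tfrac14+i\tau(\tau-1)}\leq(i+\sqrt i)\,\tau.
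$$
\end{theorem}

For $i=1$ this is Derksen's bound $2\tau$. For $i\geq2$ it is strictly smaller than (\ref{eqCS}) exactly when $i>(\tau-1)(\tau-2)$. We claim no improvement for the remaining values of $i$. The hypothesis on the characteristic cannot be dropped (Example~\ref{ex3}).

Theorem~\ref{theo1} also bears on the Koszul groups $K_{p,q}(\mathbb P^n,\mathcal O(d))$ of Veronese embeddings. Extending \cite{EL}, Ein, Erman and Lazarsfeld found a range of $p$ in which these groups are nonzero, and they conjectured that it is optimal \cite{EEL}. Fix $d$. Their range and Proposition~\ref{propsharp} below together show that the least $p$ for which the group is nonzero for some $n$ equals
$$
\frac1{d!}\Big(\frac{dq}{d-1}\Big)^d+O(q^{d-1})\qquad(q\to\infty).
$$
This is the conjectured leading term. The case $d=2$ was known from \cite{JPW}. Park's vanishing theorem \cite{Park} concerns the opposite regime, where $n$ and $q$ are fixed and $d$ grows.

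As in \cite{BCR,CS}, we bound the Koszul homology of $T$. Our tool is the Laplacian of the Koszul complex. Theorem~\ref{theo3} is an instance of Garland's method \cite{Garland}, and Laplacians were applied to the quadratic case in \cite{FH,DW}. In higher degree the Laplacian has negative terms that are too large to give Theorems~\ref{theo1} and \ref{theo2}. The main idea of this paper is to absorb them by passing to a larger complex with the same homology. It is built from the classical expression of moments in terms of cumulants.

\section{Examples}
\begin{example}\label{ex1}
Let the cyclic group of order $d$ act on $V=K^n$ by scalars, so that $R=\bigoplus_kT_{kd}$ and $\beta_G(V)=\tau_G(V)=d$. We recall the argument of \cite{EEL}. The elements $x_1^d,\dots,x_n^d$ form a regular sequence in $R$. Hence $\Tor^S(R,K)$ is the homology of the Koszul complex $\bigwedge\overline R_d\otimes\overline R$, where $\overline R=R/(x_1^d,\dots,x_n^d)$.

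Suppose that $(d!\,i)^{1/d}\geq2d$. Let $m$ be the largest multiple of $d$ with $m+d\leq(d!\,i)^{1/d}$, and put $n=m+i$ and $f=(x_1\cdots x_m)^{d-1}$. At most $(m+d)^d/d!\leq i$ monomials of $\overline R_d$ divide $f$. Add monomials $x_1^{d-1}x_s$ with $s>m$ to these divisors, to get a list $u_1,\dots,u_i$. Each $u_a$ annihilates $f$, so $u_1\wedge\dots\wedge u_i\otimes f$ is a cycle. It cannot occur as a term of a boundary, because that would require a divisor of $f$ in $\overline R_d$ outside the list. Therefore
$$
\beta_G^i(V)\geq di+(d-1)m\geq di+(d-1)(d!\,i)^{1/d}-2d(d-1).
$$
For the finitely many other $i$ we have $\beta^i_G(V)\geq di$ when $n$ is large. This proves the second assertion of Theorem~\ref{theo1}. It also shows that the exponent in Theorem~\ref{theo2} cannot be lowered in general.
\end{example}

\begin{example}\label{ex2}
Choose $V$ with $\beta_G(V)=\beta(G)=\beta$, and consider $R=K[V^{\oplus k}]^G$. The $\mathrm{GL}_k$-module $R_+/R_+^2$ contains a vector of weight $(\beta,0,\dots,0)$, and hence a copy of $\operatorname{Sym}^\beta K^k$. So $R$ has at least $k^\beta/\beta!$ minimal generators, and only $O(k^{\beta-1})$ of its minimal generators have degree less than $\beta$.

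Given $i$, take $k=O(i^{1/\beta})$ with $k^\beta/\beta!-k\dim V\geq i$. Then $R$ has codimension at least $i$ over $S$, so $\Tor_i^S(R,K)\neq0$. The Koszul complex shows that all degrees in this space are at least the sum of the $i$ smallest degrees of generators. Thus $\beta_G^i(V^{\oplus k})\geq\beta i-O(i^{1-1/\beta})$. Together with Theorem~\ref{theo2} this gives
$$
\lim_{i\to\infty}\frac1i\sup_V\beta_G^i(V)=\beta(G).
$$
\end{example}

\begin{example}\label{ex3}
Let $K$ have characteristic $3$, let $i\geq3$ be odd, and let $G=\{\pm1\}$ act on $V=K^n$ with $n=3i+1$. In multidegree $(1,\dots,1)$, the space $\Tor_i^S(R,K)$ is $\widetilde H_{i-1}(M_n;K)$, where $M_n$ is the matching complex of the complete graph on $n$ vertices. Bouc proved that $\widetilde H_{i-1}(M_{3i+1};\mathbb Z)\cong\mathbb Z/3$ (see \cite{Bouc} and \cite[Section 1]{SW}). So $\beta_G^i(V)\geq3i+1$, and (\ref{eqCS}) is an equality. The bounds of all three theorems fail here for large $i$.
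\end{example}

\section{An explicit degree bound for syzygies}
The representation $V$ is defined over a finitely generated field, and our numerical invariants do not change under field extension. So from now on $K=\C$.

For a subspace $U\subseteq T_d$, let $H_i(U;T)$ be the Koszul homology of $T$ with respect to a basis of $U$, and put
$$
s_i(U)=\max_{0\leq k\leq i}\big(\deg H_k(U;T)-dk\big).
$$

\begin{lemma}\label{lemred}
If $d\geq\beta_G(V)$ and $U\subseteq I_d$, then $\beta_G^i(V)\leq di+s_i(U)$.
\end{lemma}
\begin{proof}
Define $s_i(\mathbf g)$ by the same formula for any list $\mathbf g$ of forms of degree at most $d$. If $h$ is another such form, then the exact sequence
$$
H_k(\mathbf g;T)\to H_k(\mathbf g,h;T)\to H_{k-1}(\mathbf g;T)[-\deg h]
$$
shows that $s_i(\mathbf g,h)\leq s_i(\mathbf g)$. Equality holds if $h$ lies in the ideal $(\mathbf g)$, since then $H_k(\mathbf g;T)$ is a direct summand of $H_k(\mathbf g,h;T)$. Let $\mathbf f=(f_1,\dots,f_r)$ and let $\mathbf u$ be a basis of $U$. We get $s_i(\mathbf f)=s_i(\mathbf f,\mathbf u)\leq s_i(\mathbf u)$. The lemma follows because $\Tor_i^S(R,K)=H_i(\mathbf f;T)^G$.
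\end{proof}

We give every polynomial ring the Fischer inner product: distinct monomials are orthogonal, and $\|x^\alpha\|^2=\alpha!$. A polynomial $g$ is identified with the operator of multiplication by $g$. Its adjoint is $g^*=\overline g(\partial)$. Inequalities between operators refer to Hermitian forms, and $\re Y=(Y+Y^*)/2$. We will often use that
\begin{equation}\label{eqbinom}
\sum_{|\alpha|=k}\frac{x^\alpha\partial^\alpha}{\alpha!}=\binom ek\qquad\text{on }T_e.
\end{equation}

Consider the Koszul complex of a finite list of homogeneous polynomials $g$. We declare the standard basis of the exterior algebra to be orthonormal. Let $\iota_g$ be contraction with the exterior generator belonging to $g$, so that the differential is $\delta=\sum_gg\,\iota_g$. The operator $\iota_g\iota_h^*+\iota_h^*\iota_g$ is $1$ for $g=h$ and $0$ otherwise. It follows that
\begin{equation}\label{eqLap}
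\|\delta\omega\|^2+\|\delta^*\omega\|^2=\sum_g\|g^*\omega\|^2+\sum_{g,h}\big\langle[h^*,g]\,\iota_g\omega,\iota_h\omega\big\rangle.
\end{equation}
If the homology is nonzero in some bidegree, then there is a nonzero cycle $\omega$ of that bidegree orthogonal to all boundaries. It satisfies $\delta\omega=\delta^*\omega=0$, and we call it \emph{harmonic}.

\begin{proposition}\label{propGar}
If $j\geq d\geq2$ and $H_i(T_d;T)_{di+j}\neq0$, then
$$
j(j-1)\leq i\,d(d-1).
$$
\end{proposition}
\begin{proof}
Let $\{u_a\}$ be the basis $\{x^\alpha/\sqrt{\alpha!}\}$ of $T_d$, and let $\omega\in\bigwedge^iT_d\otimes T_j$ be harmonic of norm $1$. Expanding $\langle\delta\delta^*\omega,\omega\rangle=0$ and using (\ref{eqbinom}) gives
$$
\binom jd=\sum_{a,b}\langle u_au_b^*\,\iota_a\omega,\iota_b\omega\rangle=\langle Y\widehat\omega,\widehat\omega\rangle.
$$
Here $\widehat\omega=\sum_au_a\otimes\iota_a\omega$ has squared norm $i$, and $Y$ acts on the factors $T_d\otimes T_j$ by $Y(p\otimes q)=\sum_bu_b\otimes p\,u_b^*q$.

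Write $p\otimes q$ as a polynomial $p(y)q(x)$. By Taylor's formula, $YF$ is the coefficient of $t^d$ in $F(x,x+ty)$. In particular $Y$ commutes with $\mathrm{GL}_n$. By Pieri's rule, $T_d\otimes T_j$ is the orthogonal sum of the irreducible modules generated by
$$
F_k(y,x)=(x_1y_2-x_2y_1)^ky_1^{d-k}x_1^{j-k},\qquad0\leq k\leq d
$$
(only $k=0$ occurs if $n=1$). Substitution gives $YF_k=(-1)^k\binom{j-k}{d-k}F_k$.

Since $\delta\omega=0$, the vector $\widehat\omega$ is killed by the multiplication map $T_d\otimes T_j\to T_{d+j}$, so it has no component with $k=0$. The other eigenvalues are at most $\binom{j-2}{d-2}$. Hence $\binom jd\leq i\binom{j-2}{d-2}$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo3}]
By Proposition~\ref{propGar}, the number $j=s_i(T_\tau)$ satisfies $j(j-1)\leq i\tau(\tau-1)$. (If $j<\tau$ this is automatic.) Lemma~\ref{lemred} with $U=T_\tau$ gives the first inequality. The second holds because $\frac14+i\tau(\tau-1)\leq(\tau\sqrt i-\frac12)^2$.
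\end{proof}

\section{A deformation of the Koszul complex}\label{sec4}
Fix $d\geq2$ and a parameter $0\leq\varepsilon\leq1$. The letter $C$ denotes positive constants that depend only on $d$, unless stated otherwise. They never depend on $n$ or $\varepsilon$.

\begin{lemma}\label{lemw}
There are positive numbers $w_1=1,w_2,\dots,w_{d-1}$ with the following property. Define $\gamma_k$ by
$$
W(t)=\sum_{k=1}^{d-1}w_k\frac{t^k}{k!},\qquad
\Gamma(t)=1-\exp(-W(t))=\sum_{k\geq1}\gamma_k\frac{t^k}{k!}.
$$
Then $\gamma_1,\dots,\gamma_{d-1}>0>\gamma_d$, and
\begin{equation}\label{eqw}
(1+\varepsilon)k(w_k-\gamma_k)=(d-k)\gamma_k\qquad(2\leq k<d).
\end{equation}
The $w_k$ and $\gamma_k$ are polynomials in $\varepsilon$, and $\gamma_d=-(d-1)^d$ when $\varepsilon=0$.
\end{lemma}
\begin{proof}
The relation $W=\Gamma+\Gamma^2/2+\cdots$ says that $w_1=\gamma_1$ and $w_k=\gamma_k+p_k(\gamma_1,\dots,\gamma_{k-1})$ for $k\geq2$, where $p_k$ is a nonzero polynomial with nonnegative coefficients. Put $\gamma_1=1$, and define recursively $\gamma_k=(1+\varepsilon)kp_k/(d-k)$ for $2\leq k<d$. The condition $w_d=0$ gives $\gamma_d=-p_d<0$.

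It remains to compute $\gamma_d$ for $\varepsilon=0$. In this case $kw_k=d\gamma_k$ for $2\leq k<d$, so
$$
tW'-d\,\Gamma+(d-1)t\equiv-\gamma_d\,t^d/(d-1)!\pmod{t^{d+1}}.
$$
Multiplying by $E=\exp W=\sum_kE_kt^k$ gives
$$
tE'-d(E-1)+(d-1)tE\equiv-\gamma_d\,t^d/(d-1)!\pmod{t^{d+1}}.
$$
Thus $(d-k)E_k=(d-1)E_{k-1}$ for $1\leq k<d$, and so $E_{d-1}=(d-1)^{d-1}/(d-1)!$. The coefficient of $t^d$ now gives $\gamma_d=-(d-1)^d$.
\end{proof}

Let $B$ be the polynomial ring over $T$ in new variables $z_\alpha$, where $\alpha\in\mathbb N^n$ and $2\leq|\alpha|<d$. We set $\deg z_\alpha=|\alpha|$, and for $|\alpha|=1$ we write $z_\alpha=x^\alpha$. For $f\in T$ define $\widetilde f\in B$ by
$$
\Psi(y)=\exp\Big(\sum_{1\leq|\alpha|<d}\sqrt{w_{|\alpha|}/\alpha!}\;z_\alpha y^\alpha\Big),\qquad
\widetilde f=f(\partial_y)\Psi(y)\big|_{y=0}.
$$
The map $f\mapsto\widetilde f$ is linear and preserves degrees. Setting the new variables to zero turns $\widetilde f$ into $f$.

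\begin{lemma}\label{lemcomm}
For $f,h\in T$ and $1\leq|\nu|<d$ we have
\begin{equation}\label{eqcomm}
[\widetilde h^*,\widetilde f\,]=\sum_{\alpha\neq0}\frac{\gamma_{|\alpha|}}{\alpha!}\big(\widetilde{\partial^\alpha h}\big)^*\,\widetilde{\partial^\alpha f},\qquad
[z_\nu^*,\widetilde f\,]=\sqrt{w_{|\nu|}/\nu!}\;\widetilde{\partial^\nu f}.
\end{equation}
Moreover, $\|\widetilde f\|\leq C\|f\|$ for $f\in T_d$.
\end{lemma}
\begin{proof}
Let $\Psi^*(v)$ be the series obtained from $\Psi(v)$ by replacing each $z_\alpha$ by $z_\alpha^*=\partial/\partial z_\alpha$. The commutator of the exponents of $\Psi^*(v)$ and $\Psi(y)$ is the scalar $W(y\cdot v)$. Therefore
\begin{equation}\label{eqPsi}
\Psi^*(v)\Psi(y)=\exp\big(W(y\cdot v)\big)\,\Psi(y)\Psi^*(v).
\end{equation}
This can be rewritten as
$$
[\Psi^*(v),\Psi(y)]=\Gamma(y\cdot v)\,\Psi^*(v)\Psi(y)=\sum_{\alpha\neq0}\frac{\gamma_{|\alpha|}}{\alpha!}\,v^\alpha\Psi^*(v)\,y^\alpha\Psi(y).
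$$
Apply $\overline h(\partial_v)f(\partial_y)$ at $v=y=0$. Since $f(\partial_y)(y^\alpha\Psi)|_{y=0}=\widetilde{\partial^\alpha f}$, we get the first formula. The second follows from $\partial\Psi/\partial z_\nu=\sqrt{w_{|\nu|}/\nu!}\,y^\nu\Psi$.

Finally, apply (\ref{eqPsi}) to $1\in B$ and take the constant term. This gives $\|\widetilde f\|^2=d!\,E_d\|f\|^2$ for $f\in T_d$, where $E_d$ is the coefficient of $t^d$ in $\exp W$.
\end{proof}

Let $U\subseteq T_d$ have orthonormal basis $\{u_a\}$. Choose $\kappa>0$ and $\sigma\in\mathbb R$, and put $\mu_k=(1+\varepsilon)k\kappa$. For $2\leq|\alpha|<d$ define
$$
g_\alpha=\sqrt{\mu_{|\alpha|}}\,z_\alpha+\widetilde{h_\alpha},\qquad
h_\alpha=\begin{cases}\sigma x^\alpha/\sqrt{\alpha!}&\text{if }|\alpha|=2,\\0&\text{otherwise.}\end{cases}
$$
The parameter $\sigma$ is needed only in Section~\ref{sec6}. Consider the operators
$$
Q=\sum_a\widetilde{u_a}\,\widetilde{u_a}^*,\qquad P=Q+\sum_\alpha g_\alpha g_\alpha^*.
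$$
They preserve each homogeneous component $B_D$. The next proposition reduces the vanishing of Koszul homology to an inequality for $P$.

\begin{proposition}\label{propkey}
There is an $\eta>0$, depending only on $d$, such that the following holds for $|\sigma|\leq\eta\sqrt\kappa$. Suppose that $H_i(U;T)_{di+j}\neq0$, and that
$$
P-\kappa(D-j)\geq\lambda\quad\text{on }B_D\text{ for all }D\geq j.
$$
Then $\lambda\leq|\gamma_d|\,i$.
\end{proposition}
\begin{proof}
We first change the complex. If $d\geq3$ and $|\alpha|=2$, then
\begin{equation}\label{eqquad}
\widetilde{x^\alpha}/\sqrt{\alpha!}=x^\alpha/\sqrt{\alpha!}+\sqrt{w_2}\,z_\alpha.
\end{equation}
So for small $\eta$ the $g_\alpha$ form a regular sequence with quotient ring $T$. In the quotient, $z_\alpha=0$ for $|\alpha|>2$ and $z_\alpha=s\,x^\alpha/\sqrt{\alpha!}$ for $|\alpha|=2$, where $|s|\leq C\eta$. Thus $\Psi$ becomes $\exp(t+s\sqrt{w_2}\,t^2/2)$ with $t=x\cdot y$. On $T_d$, the image of $\widetilde f$ is therefore $f$ times a constant $1+O(\eta)$, which is nonzero for small $\eta$. It follows that $H_i(U;T)$ is the Koszul homology of $B$ with respect to the list of all $\widetilde{u_a}$ and $g_\alpha$. (For $d=2$ we have $B=T$ and there is nothing to prove.)

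Let $\omega$ be a harmonic element of this complex, of norm $1$, homological degree $i$ and degree $di+j$. Write $\iota_a$ and $\iota_\alpha$ for the contractions, and put
$$
A_\alpha=\frac1{\sqrt{\alpha!}}\Big(\sum_a\widetilde{\partial^\alpha u_a}\,\iota_a+\sum_\nu\widetilde{\partial^\alpha h_\nu}\,\iota_\nu\Big).
$$
By (\ref{eqLap}) and (\ref{eqcomm}),
\begin{multline*}
0=\langle P\omega,\omega\rangle+\sum_{1\leq|\alpha|\leq d}\gamma_{|\alpha|}\|A_\alpha\omega\|^2\\
+\sum_{2\leq|\alpha|<d}\Big(2\sqrt{\mu_{|\alpha|}w_{|\alpha|}}\,\re\langle A_\alpha\omega,\iota_\alpha\omega\rangle+\mu_{|\alpha|}\|\iota_\alpha\omega\|^2\Big).
\end{multline*}
The terms with $|\alpha|=1$ are nonnegative. For $2\leq|\alpha|=k<d$, completing the square and using (\ref{eqw}) shows that the three terms belonging to $\alpha$ add up to at least
$$
\mu_k\Big(1-\frac{w_k}{\gamma_k}\Big)\|\iota_\alpha\omega\|^2=-\kappa(d-k)\|\iota_\alpha\omega\|^2.
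$$
For $|\alpha|=d$ the $h_\nu$ do not contribute to $A_\alpha$. As the $u_a$ are orthonormal, we get $\sum_{|\alpha|=d}\|A_\alpha\omega\|^2=\sum_a\|\iota_a\omega\|^2\leq i$. Hence
\begin{equation}\label{eqkey}
\langle P\omega,\omega\rangle-\kappa\sum_{2\leq|\alpha|<d}(d-|\alpha|)\|\iota_\alpha\omega\|^2\leq|\gamma_d|\,i.
\end{equation}
Expand $\omega$ in the standard basis of the exterior algebra. The coefficient $\omega_\Sigma$ of the basis element indexed by an $i$-element set $\Sigma$ has degree
$$
D(\Sigma)=j+\sum_{g_\alpha\in\Sigma}(d-|\alpha|).
$$
So the left side of (\ref{eqkey}) is $\sum_\Sigma\big\langle(P-\kappa(D(\Sigma)-j))\omega_\Sigma,\omega_\Sigma\big\rangle\geq\lambda$.
\end{proof}

We end this section with an estimate for $\widetilde f-f$. Let $B_{D,e}$ be the part of $B_D$ of degree $e$ in $x_1,\dots,x_n$, and put $N=D-e$. A function of $e$ will also denote the operator on $B_D$ that acts on each $B_{D,e}$ by the corresponding scalar. Let $N_k=\sum_{|\alpha|=k}z_\alpha z_\alpha^*$. This operator counts the degree in the variables $z_\alpha$ with $|\alpha|=k$, so $N_1=e$ and $\sum_{k\geq2}kN_k=N$.

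For $f\in T_d$ we have an orthogonal decomposition $\widetilde f=f+\sum_\rho f^\rho$, where $f^\rho$ has degree $\rho_k$ in the $z_\alpha$ with $|\alpha|=k$. The index $\rho=(\rho_1,\dots,\rho_{d-1})$ satisfies $\sum_kk\rho_k=d$ and $m(\rho):=\sum_{k\geq2}\rho_k\geq1$. In particular $\rho_1+2m(\rho)\leq d$. We claim that
\begin{equation}\label{eqrho}
\sum_au_a^\rho(u_a^\rho)^*\leq C\,e^{\rho_1}N^{m(\rho)}.
\end{equation}
By Lemma~\ref{lemcomm}, the map $f\mapsto f^\rho$ has norm at most $C$. So the left side is at most $C\sum_vvv^*$, where $v$ runs over the monomials of multidegree $\rho$, scaled to norm $1$. By (\ref{eqbinom}) this last sum is $\prod_k\binom{N_k}{\rho_k}$, which proves (\ref{eqrho}).

\section{A bound in terms of the degrees of the generators}
\begin{proposition}\label{propcrude}
Let $2\leq d\leq l$ and $c>0$. Suppose that $U\subseteq T_d$ has an orthonormal basis $\{u_a\}$ such that $\Phi=\sum_au_au_a^*\geq c\binom ld$ on $T_l$. Then $s_i(U)\leq C\,i^{1/d}$ for all $i\geq1$, where $C$ depends only on $d$, $l$ and $c$.
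\end{proposition}
\begin{proof}
We have $\Phi\geq c\binom ed$ on $T_e$ for all $e\geq l$. Indeed, if this holds for $e$ and $b\in T_{e+1}$, then (\ref{eqbinom}) gives
$$
(e+1-d)\langle\Phi b,b\rangle=\sum_{s=1}^n\langle\Phi\,\partial_sb,\partial_sb\rangle\geq c\binom ed(e+1)\|b\|^2.
$$
The same inequality then holds on $B_{D,e}$ for $e\geq l$.

Suppose that $H_i(U;T)_{di+j}\neq0$ with $j\geq2l$. Take $\varepsilon=1$, $\sigma=0$ and $\kappa=c\,j^{d-1}/(2d)^d$. Then $P=Q+2\kappa N$. Let $D\geq j$. The inequality $\|b+b'\|^2\geq\frac12\|b\|^2-\|b'\|^2$ and (\ref{eqrho}) show that $Q\geq\frac12\Phi-CD^{d-1}$ on $B_D$. Put $\theta=(j/D)^{d-1}$. Since $Q\geq\theta Q$, we obtain
$$
P-\kappa(D-j)\geq\kappa j-Cj^{d-1}+\Big(\frac\theta2\Phi+\kappa(N-e)\Big).
$$
The operator in parentheses preserves each $B_{D,e}$, and it is nonnegative there. This is clear if $e\leq D/2$. If $e>D/2$, then $e>l$ and
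$$
\frac\theta2\Phi\geq\frac c2\Big(\frac jD\Big)^{d-1}\Big(\frac ed\Big)^d\geq\kappa e.
$$
Proposition~\ref{propkey} gives $c\,j^d/(2d)^d\leq C(j^{d-1}+i)$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo2}]
Put $d=\beta_G(V)$, $l=|G|$ and $U=I_d$. Let $x_1,\dots,x_n$ be orthonormal for a $G$-invariant Hermitian form on $T_1$. The operator $\Phi=\sum_au_au_a^*$ does not depend on the orthonormal basis of $U$. As $I$ is generated in degree at most $d$, we have $UT_{l-d}=I_l=T_l$. Hence $\Phi$ is positive definite on $T_l$. By Lemma~\ref{lemred} and Proposition~\ref{propcrude}, it suffices to bound its least eigenvalue on $T_l$ from below in terms of $G$ alone.

Decompose $T_1$ as an orthogonal sum of irreducible representations. This defines a multigrading of $T$ for which $U$ is homogeneous, so we may take the $u_a$ multihomogeneous. Each multigraded component of $T_l$ is preserved by $\Phi$. It lies in a subring $T'=\operatorname{Sym}(T_1')$, where $T_1'$ is a sum of at most $l$ of the irreducible summands.

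If $u_a\notin T'$, then $u_a^*$ vanishes on $T'$. The other $u_a$ form an orthonormal basis of the degree $d$ part of the ideal $(T'_+)^GT'$. So the eigenvalues of $\Phi$ on $T'_l$ depend only on $d$ and on the unitary representation $T_1'$. For a given $G$ there are finitely many possibilities for these data, and hence finitely many eigenvalues occur. All of them are positive.
\end{proof}

\section{The sharp bound for finite groups}\label{sec6}
For $U=T_d$ the estimates of the previous section can be made precise enough to lose only an additive constant.

\begin{proposition}\label{propsharp}
For every $d\geq2$ there is a constant $C_d$, independent of $n$, such that $H_i(T_d;T)_{di+j}\neq0$ implies
$$
j\leq(d-1)(d!\,i)^{1/d}+C_d.
$$
\end{proposition}
\begin{proof}
For $d=2$ this follows from Proposition~\ref{propGar}, so let $d\geq3$. We may assume that $j$ is large in terms of $d$. Use the basis $\{u_a\}=\{x^\nu/\sqrt{\nu!}\}$ of $U=T_d$ and the parameters
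$$
\kappa=\frac{j^{d-1}}{(d-1)!},\qquad\varepsilon=\frac Aj,\qquad\sigma=-\sqrt{\frac{w_2}{\mu_2}}\binom j{d-2}.
$$
The constant $A$, which depends only on $d$, will be chosen last. Until then, no constant depends on $A$. For large $j$ we have $\varepsilon\leq1$ and $|\sigma|\leq\eta\sqrt\kappa$. We will prove that
\begin{equation}\label{eqgoal}
P-\kappa(D-j)\geq\frac{j^d}{d!}-Cj^{d-1}\quad\text{on }B_D\text{ for all }D\geq j.
\end{equation}

\emph{Step 1: expanding $P$.} Put $X=\sum_{|\alpha|=2}x^\alpha z_\alpha^*/\sqrt{\alpha!}$. Using (\ref{eqquad}) and dropping the nonnegative terms $\widetilde{h_\alpha}\widetilde{h_\alpha}^*$, we get
$$
\sum_\alpha g_\alpha g_\alpha^*\geq(1+\varepsilon)\kappa N-2\sqrt{w_2}\binom j{d-2}\big(\re X+\sqrt{w_2}\,N_2\big).
$$
Put $Y_\rho=\sum_au_a(u_a^\rho)^*$. For any $0<\theta\leq1$, (\ref{eqbinom}) gives
$$
Q\geq\theta Q\geq\theta\binom ed+2\theta\sum_\rho\re Y_\rho.
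$$
For $\rho^0=(d-2,1,0,\dots,0)$ we have $f^{\rho^0}=\sum_{|\alpha|=2}\sqrt{w_2/\alpha!}\,z_\alpha\,\partial^\alpha f$. Also
$$
\sum_au_a(\partial^\alpha u_a)^*=x^\alpha\sum_{|\nu|=d-2}\frac{x^\nu\partial^\nu}{\nu!}\qquad(|\alpha|=2).
$$
Hence $Y_{\rho^0}=\sqrt{w_2}\,X\binom e{d-2}$, where $\binom e{d-2}$ is applied first. Altogether,
\begin{multline}\label{eqexp}
P-\kappa(D-j)\geq\theta\binom ed+\kappa(j-e)+A'j^{d-2}N\\
+2\re Z+2\theta\sum_{\rho\neq\rho^0}\re Y_\rho,
\end{multline}
where $A'=A/(d-1)!-C$ and
$$
Z=\sqrt{w_2}\,X\Big(\theta\binom e{d-2}-\binom j{d-2}\Big).
$$
We will choose $A$ so large that $A'\geq 0$.

\emph{Step 2: the off-diagonal terms.} Suppose that an operator $Y$ maps each $B_{D,e}$ to $B_{D,e+s}$ with norm at most $\phi(e)$, and put $\phi(e)=0$ for $e<0$. From $2\|b_e\|\|b_{e+s}\|\leq\|b_e\|^2+\|b_{e+s}\|^2$ we get
\begin{equation}\label{eqband}
2\re Y\geq-\phi(e)-\phi(e-s).
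\end{equation}
Put $M=\max(e,j,\sqrt D)$, so that $N\leq M^2$. If $1\leq s\leq d$, then replacing $e$ by $e-s$ does not increase $M$, and it increases $N$ by at most $d$.

The operator $Y_\rho$ raises $e$ by $d-\rho_1$. Apply the Cauchy--Schwarz inequality to $\langle Y_\rho b,b'\rangle=\sum_a\langle(u_a^\rho)^*b,u_a^*b'\rangle$. By (\ref{eqbinom}) and (\ref{eqrho}), the norm of $Y_\rho$ on $B_{D,e}$ is at most $CM^{(d+\rho_1)/2}N^{m/2}$, where $m=m(\rho)$. Let $\rho\neq\rho^0$. If $m=1$, then $\rho_1\leq d-3$, and the norm is at most $CM^{d-2}\sqrt{MN}$. If $m\geq2$, then it is at most $CM^{d-m}N^{m/2}\leq CM^{d-2}N$. So (\ref{eqband}) gives
\begin{equation}\label{eqY}
2\re Y_\rho\geq-CM^{d-2}(M+N)\qquad(\rho\neq\rho^0).
\end{equation}
In the same way, $X$ raises $e$ by $2$ and has norm at most $CM\sqrt N$ on $B_{D,e}$. Note also that $\binom ed\geq e^d/d!-CM^{d-1}$.

\emph{Step 3: the case $D\leq j^2$.} Here $M=\max(e,j)$, and we take $\theta=1$. We have $\big|\binom e{d-2}-\binom j{d-2}\big|\leq C|e-j|M^{d-3}$. So (\ref{eqband}) yields
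\begin{align*}
2\re Z&\geq-C(|e-j|+1)M^{d-2}\sqrt{N+1}\\
&\geq-\frac{(e-j)^2M^{d-2}}{2\,d!}-CM^{d-2}(N+1).
\end{align*}
On the other hand,
$$
e^d-j^d-dj^{d-1}(e-j)=(e-j)^2\sum_{k=0}^{d-2}(k+1)j^ke^{d-2-k}\geq(e-j)^2M^{d-2}.
$$
Substituting these inequalities and (\ref{eqY}) into (\ref{eqexp}), we find a constant $C_1$ with
$$
P-\kappa(D-j)\geq\frac{j^d}{d!}+\frac{(e-j)^2M^{d-2}}{2\,d!}-C_1M^{d-2}(M+N)+A'j^{d-2}N.
$$
The right side is a function of $e$. Put $L_1=\max(2,16\,d!\,C_1)$. If $e>L_1j$, then $(e-j)^2\geq e^2/4$ and $M+N\leq e+j^2\leq2e^2/L_1$, so the second term outweighs the third. If $e\leq L_1j$, then the third term is at least $-C_1L_1^{d-1}j^{d-1}-C_1L_1^{d-2}j^{d-2}N$. Thus (\ref{eqgoal}) holds in this case, provided $A'\geq C_1L_1^{d-2}$.

\emph{Step 4: the case $D>j^2$.} Here $M=\max(e,\sqrt D)$, and we take $\theta=(j/\sqrt D)^{d-2}$. We have $j^{d-2}\leq\theta M^{d-2}$ and $N\leq D\leq M\sqrt D$. It follows that each of $\kappa e$, $\theta M^{d-2}(M+N)$ and the norm of $Z$ on $B_{D,e}$ is at most $C\theta M^{d-1}\sqrt D$. By (\ref{eqexp}), (\ref{eqband}) and (\ref{eqY}), there is a constant $C_2$ with
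$$
P-\kappa(D-j)\geq\kappa j+\theta\Big(\frac{e^d}{d!}-C_2M^{d-1}\sqrt D\Big)+A'j^{d-2}N.
$$
Put $L_2=\max(1,d!\,C_2)$. If $e>L_2\sqrt D$, then the middle term is nonnegative. If $e\leq L_2\sqrt D$, then it is at least $-C_2L_2^{d-1}j^{d-2}D$, and $N\geq D/2$ as soon as $j\geq2L_2$. Since $\kappa j\geq j^d/d!$, (\ref{eqgoal}) holds in this case, provided $A'\geq2C_2L_2^{d-1}$.

\emph{Step 5: conclusion.} Fix $A$ so that both conditions on $A'$ hold. From now on the constants may depend on $A$, and so they still depend only on $d$. By Lemma~\ref{lemw} we have $|\gamma_d|\leq(d-1)^d(1+C/j)$. Proposition~\ref{propkey} and (\ref{eqgoal}) give
$$
\frac{j^d}{d!}-Cj^{d-1}\leq(d-1)^d\Big(1+\frac Cj\Big)i.
$$
Hence $j^d(1-C/j)\leq(d-1)^d\,d!\,i$. For $j>C$ we have $(1-C/j)^{1/d}\geq1-C/j$, and we conclude that $j-C\leq(d-1)(d!\,i)^{1/d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo1}]
If $\tau_G(V)\leq d$, then $\beta_G(V)\leq d$ and $I_d=T_d$. By Lemma~\ref{lemred} and Proposition~\ref{propsharp},
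$$
\beta_G^i(V)\leq di+s_i(T_d)\leq di+(d-1)(d!\,i)^{1/d}+C_d.
$$
After enlarging $C_d$ if necessary, the lower bound is given by Example~\ref{ex1}.
\end{proof}

\end{document}
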